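\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathcal F}
\newcommand{\U}{\mathcal U}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\Tr}{\mathcal T}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\newcommand{\ls}{\lesssim}
\newcommand{\gs}{\gtrsim}
\newcommand{\la}{\lessapprox}
\newcommand{\pd}{\partial}
\newtheorem{lemma}{Lemma}
\newtheorem{kor}{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}

\begin{document}

\title[Modified Zakharov-Kuznetsov equation in 2 D]{Non-uniqueness below $H^{1/4}$ for the modified Zakharov-Kuznetsov equation in two space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $s<\frac14$ there is a dense set of data in $H^s(\R^2)$ from each of which the modified Zakharov-Kuznetsov equation, focusing or defocusing, has a continuum of solutions, all of them limits in $C([0,T];H^s)$ of smooth solutions. Together with Kinoshita's theorem this shows that the Cauchy problem is locally well-posed in $H^s(\R^2)$ if and only if $s\ge\frac14$. In particular it is ill-posed in the critical space $L^2(\R^2)$.
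\end{abstract}

\maketitle

\section{Introduction and main result}

We consider real valued solutions of the modified Zakharov-Kuznetsov (mZK) equation
\begin{equation}\label{mZK}
u_t+\pd_x\Delta u+\sigma\pd_x(u^3)=0,\qquad u(0,x,y)=u_0(x,y),\qquad (x,y)\in\R^2,
\end{equation}
where $\sigma=1$ (focusing case) or $\sigma=-1$ (defocusing case). Local well-posedness in $H^s(\R^2)$ is due to Biagioni and Linares \cite{BL} for $s=1$, to Linares and Pastor \cite{LP} for $s>\frac34$, and to Ribaud and Vento \cite{RV} for $s>\frac14$. The scale invariant space is $L^2(\R^2)$, and Gr\"unrock \cite{G}, who covered the full subcritical range in three dimensions, pointed out the range $0\le s\le\frac14$ in the plane as an open problem. Kinoshita \cite{Ki} then proved local well-posedness for $s=\frac14$ and showed that the flow map is not $C^3$ for $s<\frac14$. For $s\le0$ the focusing flow is not uniformly continuous \cite{LP}. More recently Correia and Kinoshita \cite{CK} reached the critical scaling for small data in an anisotropic subspace of $L^2$.

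These results do not decide whether a continuous flow exists for $0\le s<\frac14$. The modified Korteweg-de Vries equation suggests that it might. Its flow also fails to be uniformly continuous below $H^{1/4}(\R)$, see \cite{KPV,CCT}, and yet it is globally well-posed in $H^s(\R)$ for all $s>-\frac12$, as Harrop-Griffiths, Killip and Vi\c{s}an \cite{HKV} have shown. We prove that for mZK, on the contrary, uniqueness is lost immediately below $H^{1/4}$. By a \emph{smooth solution} we mean the solution with a datum in $C_c^\infty(\R^2)$, and $Q$ denotes the ground state of $\Delta Q-Q+Q^3=0$.

\begin{theorem}\label{main}
Let $\sigma=\pm1$, $0\le s<\frac14$, $\e>0$ and $\varphi\in C_c^\infty(\R^2)$, and suppose that the smooth solution with datum $\varphi$ exists on $[0,T]$. Then there are $u_0\in H^s\cap C^\infty$ with $\|u_0-\varphi\|_{H^s}+\|u_0-\varphi\|_{L^\infty}<\e$ and distributional solutions
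$$u^\om\in C([0,T];H^s(\R^2))\cap L^2([0,T];H^1_{loc}(\R^2)),\qquad \om\in[0,2\pi),$$
of \eqref{mZK}, all with the datum $u_0$, such that
\begin{enumerate}[(i)]
\item each $u^\om$ is a limit in $C([0,T];H^s)$ of smooth solutions;
\item if $\om\ne\om'$, then $u^\om$ and $u^{\om'}$ do not coincide on any interval $[0,T']$, $T'>0$.
\end{enumerate}
If $\sigma=-1$ or $\|\varphi\|_{L^2}<\|Q\|_{L^2}$, the $u^\om$ exist for all $t\ge0$ and have these properties for every $T$.
\end{theorem}

We remark that the $u^\om$ conserve mass, that $u_0$ may be arbitrarily small, and that the range $0<s<\frac14$ is subcritical. By (i) and (ii) the flow of smooth solutions has no continuous extension to any nonempty open subset of $H^s$, $s<\frac14$, not even with values in $\mathcal D'((0,T)\times\R^2)$, however small $T$ is. So well-posedness cannot be restored by asking for uniqueness in an auxiliary space only. In combination with \cite[Theorem 1.1]{Ki} the problem from \cite{G} is settled.

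\begin{kor}
The Cauchy problem \eqref{mZK} is locally well-posed in $H^s(\R^2)$ if and only if $s\ge\frac14$.
\end{kor}

The data in Theorem \ref{main} are dense. The following simpler result shows that they are meagre, at least where smooth solutions are known to be global. Let $\mathcal O=L^2(\R^2)$ if $\sigma=-1$ and $\mathcal O=\{\|u_0\|_{L^2}<\|Q\|_{L^2}\}$ if $\sigma=1$.

\begin{theorem}\label{generic}
There is a $G_\delta$-subset $\mathcal G$ of $\mathcal O$, containing $\mathcal O\cap C_c^\infty$, with the following property. If test functions converge in $L^2$ to $u_0\in\mathcal G$, then the corresponding solutions converge in $C([0,T];L^2)$ for every $T$, and the limit depends only on $u_0$.
\end{theorem}

The datum in Theorem \ref{main} is $\varphi$ plus a lacunary sum of wave packets with disjoint supports. A packet of frequency $N$ can have an $H^s$-norm of size $N^{s-\frac14+}$ and still amplify a transverse modulation $\cos(y+\vartheta)$ at the rate $N^{0+}$. In a short time it gains any given power of $N$. It then runs through all packets of lower frequency, imprints a modulation of the same form and of size $N^{-5/2}$ on them, and leaves to the left. The next packet amplifies this seed in turn. Thus the angle $\vartheta$ is handed down from infinite frequency in an arbitrarily short time, although the datum does not depend on it. The main analytic point is an estimate with a sharp constant (Lemma \ref{sharp}), by which no error grows faster than the modulation.

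Several ideas are borrowed. The transport of uncertainty from infinitely small scales in finite time goes back to Lorenz \cite{Lo}. Cascades from high to low frequencies were used to prove non-uniqueness by Christ \cite{Ch} for generalized solutions of periodic dispersive equations, and by Coiculescu and Palasek \cite{CP} for the Navier-Stokes equations. See also \cite{GMPR,Ra} for non-unique singular solutions of equations of KdV and KP type. The solutions in \cite{Ch} are limits of solutions of forced equations, whereas (i) involves no force. The description of packets by a Schr\"odinger equation is as in \cite{CCT}, the instability is that of Benjamin and Feir \cite{BF}, and the expansion to high order follows Grenier \cite{Gre}. The weighted estimates are variants of those of Kato \cite{Ka} and of Martel and Merle \cite{MM}.

\section{Construction of approximate solutions}

After the linear change of variables of Gr\"unrock and Herr \cite{GH} and a multiplication of $u$ by a constant, \eqref{mZK} becomes
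\begin{equation}\label{sym}
P(u):=u_t+(\pd_x^3+\pd_y^3)u+\sigma D(u^3)=0,\qquad D=\pd_x+\pd_y .
\end{equation}
We work with \eqref{sym} from now on. From the local theory \cite{BL,LP,Ki} we use that the problem is well-posed in $H^1$, with a lifespan bounded below in terms of the $H^1$-norm, that higher Sobolev regularity persists, and that the mass and the energy
$$E(u)=\frac12\int(u_x^2-u_xu_y+u_y^2)-\frac\sigma4\int u^4$$
are conserved. For data in $\mathcal O\cap H^1$ the conservation laws control the $H^1$-norm, and the solutions are global.

Fix an integer $m\ge50$ with $\frac1m\le\frac14-s$ and put $K=100m$. One step of the construction depends on a large number $\rho$, the size of the lower frequencies, and on an angle $\vartheta$. We set
$$\Gamma=\rho^{50},\qquad h=\Gamma^{-1},\qquad N=\Gamma^{2m}=\rho^K,\qquad\delta=\Gamma^{\frac32}N^{-\frac14},$$
so that $\Gamma\le N^{1/100}$, and
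$$\beta=N^{-\frac{5K}2}e^{i\vartheta},\qquad\lambda=N|\beta|,\qquad\eta=\frac{\sigma\Gamma}3,\qquad a=\Big(\frac{\Gamma}{3N}\Big)^{\frac12}.$$
Implicit constants never depend on $\rho$ or $\vartheta$, and $A\la B$ means $A\ls(\log N)^CB$. The dual variable of $(x,y)$ is $\xi=(\xi_1,\xi_2)$, and $\zeta=\xi_1+\xi_2$. Let $\Lambda$ be the multiplier $(1+|\zeta|)^{1/2}$ and $\|r\|_*=\|\Lambda^{-1}r\|_{L^2}$. For $b\in\C$ and $\alpha\in\R$ we write
$$\M_bF=D\big(\operatorname{Re}(be^{iy})F\big),\qquad\Tr_\alpha F(x,y)=F(x+\alpha,y+\alpha).$$

\subsection*{An unstable packet}
Fix $\chi\in C_c^\infty((-1,1)^2)$ with $0\le\chi\le1$ and $\chi=1$ near the origin. With $\nu^2=2\chi(X,Y)^2-1$ let
$$S(\tau,X,Y)=\frac{\sinh\nu\tau}{\nu},\qquad G(\tau)=\int\chi(X,0)^2S(\tau,X,0)\,dX .$$
The function $S$ is entire in $\nu^2$. For $\tau\ge0$ we have $0\le S\le\sinh\tau$ where $\nu^2\ge0$, and $|S|\le\tau$ elsewhere. Since $S=\sinh\tau$ near the origin, $G(\tau)\sim e^\tau$ for large $\tau$. So we can choose $\tau_*\sim\log N$, independent of $\vartheta$, with
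\begin{equation}\label{tune}
\tfrac43\Gamma\lambda G(\tau_*)=1 .
\end{equation}
Put $t_*=h\tau_*$ and $t_\pm=t_*\pm N^{-3/2}$. Then
\begin{equation}\label{regime}
t_+\la h,\qquad\lambda e^{\Gamma t_+}\ls h .
\end{equation}
We look for $U(t,x,y)=a\,\U(\tau,\theta,z,X,Y)$, with $\U$ $2\pi$-periodic in $\theta$ and $z$, where
\begin{gather*}
\tau=\Gamma t,\qquad\theta=Nx+\eta y+(N^3+\eta^3)t,\qquad z=y+3\eta^2t+\vartheta,\\
X=N^{-\frac12}\big(x+3N^2(t-t_*)\big),\qquad Y=h^2\big(y+3\eta^2(t-t_*)\big).
\end{gather*}
Let $d=\pd_z+h^2\pd_Y$. On $\U$ the derivatives $\pd_x$, $\pd_y$ and $D$ act as $N\pd_\theta+N^{-1/2}\pd_X$, $\eta\pd_\theta+d$ and $N\mathcal D$, respectively, and the chain rule gives
\begin{equation}\label{profile}
\begin{split}
\frac{P(U)}{a\Gamma}={}&h^{1-6m}\mathcal A(1+\pd_\theta^2)\U+\U_\tau+\sigma\pd_\theta d^2\U+\frac\sigma3\mathcal D(\U^3)\\
&+h\big(3\pd_\theta\pd_X^2+h^{3m}\pd_X^3+d^3\big)\U .
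\end{split}
\end{equation}
Here
$$\mathcal D=\pd_\theta+N^{-1}(\eta\pd_\theta+N^{-\frac12}\pd_X+d),\qquad
\mathcal A=\pd_\theta+N^{-3}(\eta^3\pd_\theta+3N^{\frac32}\pd_X+3\eta^2d)$$
are polynomials in $h$ with constant term $\pd_\theta$.

For $l\ge0$ let $\mathcal S_l$ consist of the real trigonometric polynomials in $(\theta,z)$ with only odd harmonics in $\theta$, whose coefficients are smooth functions of $\tau\ge0$ and $(X,Y)$, vanish for $(X,Y)\notin\operatorname{supp}\chi$, and are $O(\lb\tau\rb^Ce^{l\tau})$ together with each of their derivatives. The exponent $C$ may depend on the derivative. For $l=0$ we require in addition independence of $z$. Let $\Pi$ be the projection onto the harmonics $e^{\pm i\theta}$.

\begin{lemma}\label{formal}
There is a formal power series $\U=\sum_{k,l\ge0}h^k\lambda^l\U_{kl}$ with $\U_{kl}\in\mathcal S_l$ for which the right hand side of \eqref{profile} vanishes and
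\begin{equation}\label{init}
\Pi\U|_{\tau=0}=2\chi\cos\theta+\lambda\mathcal D(2\chi\cos\theta\cos z).
\end{equation}
It satisfies $(1-\Pi)\U_{kl}=0$ for $k<6m-1$ and, with some real $q$,
$$\U_{00}=2\operatorname{Re}\big(\chi e^{i(\theta-\sigma\chi^2\tau)}\big),\qquad
\U_{01}=2\operatorname{Re}\big((-\sigma\chi S\cos z+iq)e^{i(\theta-\sigma\chi^2\tau)}\big).$$
\end{lemma}

\begin{proof}
We use induction on $k+l$ and the inclusion $\mathcal S_{l_1}\mathcal S_{l_2}\mathcal S_{l_3}\subset\mathcal S_{l_1+l_2+l_3}$. Apply $h^{6m-1}(1-\Pi)$ to \eqref{profile}. The coefficient of $h^k\lambda^l$ expresses $\pd_\theta(1+\pd_\theta^2)(1-\Pi)\U_{kl}$ by the $\U_{k'l'}$ with $k'<k$, $l'\le l$. This determines $(1-\Pi)\U_{kl}\in\mathcal S_l$, and the result is zero for $k<6m-1$.

Applying $\Pi$ removes the first term of \eqref{profile}. For $\U_{00}=2\operatorname{Re}(be^{i\theta})$ we get $b_\tau+i\sigma(b_{zz}+|b|^2b)=0$, which is solved by $b=\chi e^{-i\sigma\chi^2\tau}$. For $(k,l)\ne(0,0)$ write $\Pi\U_{kl}=2\operatorname{Re}((p+iq)e^{i(\theta-\sigma\chi^2\tau)})$ with real $p,q$. The equation becomes
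$$p_\tau-\sigma q_{zz}=g_1,\qquad q_\tau+\sigma(p_{zz}+2\chi^2p)=g_2,$$
where $g_1,g_2$ are already known, obey the bounds of $\mathcal S_l$, and do not depend on $z$ if $l=0$. On the harmonic $e^{inz}$ this is an ordinary differential equation with the matrix
$$\sigma\begin{pmatrix}0&-n^2\\n^2-2\chi^2&0\end{pmatrix}.$$
Its symmetric part has norm $\chi^2\le1$, so the propagator and its derivatives are $O(\lb\tau\rb^Ce^\tau)$. For $n=0$ the matrix is nilpotent and the growth is polynomial. Duhamel's formula gives $\Pi\U_{kl}\in\mathcal S_l$. For $(k,l)=(0,1)$ we have $g_1=g_2=0$, $p(0)=0$ and $q(0)=\chi\cos z$, whence $p=-\sigma\chi S\cos z$.
\end{proof}

From now on $\U$ is the sum over $k,l\le M$, where $M$ is large and depends only on $m$, and $0\le t\le t_+$. Then $U$ is supported in
\begin{equation}\label{suppU}
|x+3N^2(t-t_*)|\le N^{\frac12},\qquad|y|\le2\Gamma^2 .
\end{equation}
By \eqref{regime} an element of $h^k\lambda^l\mathcal S_l$ is $\la h^{k+l}$ together with its derivatives. The truncation leaves in \eqref{profile} only terms with $k+l\ge M-6m$, and each derivative in $x$ or $y$ costs at most a factor $N$. Hence, for $M$ large,
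\begin{equation}\label{resU}
\|P(U)\|_{H^3}\ls N^{-10K}.
\end{equation}
Let $f$ be the part of $U(0)$ with $l=0$. It does not depend on $\vartheta$, and
\begin{equation}\label{f}
\|\pd^\gamma f\|_{L^\infty}\ls aN^{|\gamma|},\qquad\|\pd^\gamma f\|_{L^2}\ls\delta N^{|\gamma|}.
\end{equation}
Since $\operatorname{Re}(\beta e^{iy})=\lambda N^{-1}\cos z$ at $t=0$, condition \eqref{init} says that the harmonics $e^{\pm i\theta}$ cancel in $e_0:=U(0)-f-\M_\beta f$. By Lemma \ref{formal}, $e_0$ is therefore a finite sum of terms $ge^{inNx}$ with $n\ne0$ and $\|\pd^\gamma g\|_{L^2}\ls\Gamma^{|\gamma|}\lambda h^{6m-1}\delta$. Splitting $g$ at frequency $N/4$ we find $\|ge^{inNx}\|_*\ls N^{-1/2}\|g\|_{L^2}+N^{-1}\|\nabla g\|_{L^2}$, so that
\begin{equation}\label{e0}
\|e_0\|_*\ls\lambda\Gamma\delta N^{-\frac72},\qquad\|e_0\|_{H^3}\ls\lambda .
\end{equation}

We shall identify finite sums $w=\sum_nw_n(t,x,y)e^{inNx}$ with the sequences of their \emph{modes} $w_n$, which are multiplied by convolution. The modes of $U$ are given by the harmonics of $\U$ in $\theta$. The effect of the packet on lower frequencies will be described by
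$$\Phi(x,y)=-3\sigma\int_{t_-}^{t_+}(U^2)_0(t,x,y)\,dt,\qquad(x,y)\in\Omega:=[-\rho^2,\rho^2]^2 .$$

\begin{lemma}\label{kick}
Let $\vartheta'=\vartheta+3\eta^2t_*$ and $\beta'=N^{-5/2}e^{i\vartheta'}$. There is $\alpha'\in\R$, independent of $\vartheta$, with $|\alpha'|\ls\Gamma N^{-5/2}$ and
$$\|\Phi-\alpha'-\operatorname{Re}(\beta'e^{iy})\|_{C^4(\Omega)}\la\rho^2hN^{-\frac52}.$$
\end{lemma}

\begin{proof}
By Lemma \ref{formal} and \eqref{regime} the mean of $\U^2$ in $\theta$ is
$$(\U^2)_0=p_0(\tau,X,Y)-4\sigma\lambda\chi^2S\cos z+p_1,$$
where $p_0=O(1)$ collects the terms with $l=0$, and $p_1$ and its derivatives are $\la h^2$. For $(x,y)\in\Omega$ and $t_-\le t\le t_+$ the variable $X$ covers $[-1,1]$, with $dX=3N^{3/2}dt$. Thus
$$\Phi=-\frac\sigma3\Gamma N^{-\frac52}\int_{-1}^1(\U^2)_0\,dX .$$
For fixed $X$ the arguments $(\tau,z,Y)$ differ from $(\tau_*,y+\vartheta',0)$ by an affine function of $(x,y)$, which is $O(\rho^2h^2)$ on $\Omega$ together with its gradient. We replace them by $(\tau_*,y+\vartheta',0)$, drop $p_1$, and use \eqref{tune}. The contribution of $p_0$ is $\alpha'$.
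\end{proof}

\subsection*{Passage through a background}
Let $F$ be a real smooth function with
\begin{equation}\label{F}
\operatorname{supp}F\subset\Omega,\qquad\|\pd^\gamma F\|_{L^\infty}\le C_\gamma\rho^{|\gamma|}\quad\text{for all }\gamma .
\end{equation}
Constants may now depend on the $C_\gamma$. Let $v=\sum_{k\le M}t^kv^{(k)}$ be the Taylor polynomial of the formal solution of \eqref{sym} with $v(0)=F+\M_\beta F$. By induction $v^{(k)}$ is supported in $\Omega$ and $\|\pd^\gamma v^{(k)}\|_{L^\infty}\ls\rho^{3k+|\gamma|}$. As $\rho^3t_+\le h^{1/2}$, we have on $[0,t_+]$, if $M$ was chosen large enough,
\begin{equation}\label{v}
\|\pd_t^k\pd^\gamma v\|_{L^\infty}\ls\rho^{3k+|\gamma|},\qquad\|P(v)\|_{H^3}\ls N^{-10K}.
\end{equation}
The same induction shows that replacing $\beta$ by $0$ changes $\pd^\gamma v$ by $O(|\beta|\rho^{1+|\gamma|})$. For $t\le t_-$ the supports of $v$ and $U$ are disjoint. Later on a corrector is needed. We regard $v$ as a mode with index $0$ and put
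$$|w|_k=\sum_n\sum_{|\gamma|\le k}\Gamma^{-|\gamma|}\|\pd^\gamma w_n\|_{L^\infty([0,t_+]\times\R^2)} ,$$
where $\pd^\gamma$ is a spatial derivative. Thus $|v|_k\ls1$ and $|U|_k\ls a$.

\begin{lemma}\label{cross}
There is a real smooth $w=\sum_{|n|\ls1}w_ne^{inNx}$, vanishing for $t\le t_-$, with modes supported in $\{|x|\ls N^{1/2},|y|\le2\Gamma^2\}$ and with $|w|_k\ls aN^{-1/2}$ for each $k$, such that $A=v+U+w$ satisfies
\begin{equation}\label{resA}
\|P(A)\|_{H^3}\ls N^{-10K}\qquad(0\le t\le t_+).
\end{equation}
Moreover there is $W\in C_c^\infty$, supported in $\{x+y\le-N^{1/2}\}$, with $\|W\|_{L^2}\ls\delta$ and
\begin{equation}\label{out}
\|A(t_+)-W-(1+\alpha'D)v(t_+)-\M_{\beta'}F\|_{H^3}\ls\rho^{-40}N^{-\frac52}.
\end{equation}
\end{lemma}

\begin{proof}
The $n$-th mode of $P(v+U+w)-P(v)-P(U)$ is
$$(\pd_t-in^3N^3-3n^2N^2\pd_x)w_n-\mathcal N(w)_n,$$
where
$$\mathcal N(w)_n=-(3inN\pd_x^2+\pd_x^3+\pd_y^3)w_n-\sigma(D+inN)\big((v+U+w)^3-v^3-U^3\big)_n .$$
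We define iterates, vanishing for $t\le t_-$, by $w^0=0$ and
$$w^{l+1}_n(t,x,y)=\int_{t_-}^te^{in^3N^3(t-t')}\mathcal N(w^l)_n\big(t',x+3n^2N^2(t-t'),y\big)\,dt' .$$
Each has finitely many modes. We have $|\mathcal N(0)|_k\ls Na$, and $|\mathcal N(w)-\mathcal N(w')|_k\ls N\Gamma^2|w-w'|_{k+3}$ as long as the norms of $w,w'$ and the indices of their modes are bounded. Since $t_+-t_-=2N^{-3/2}$, it follows that
$$|w^{l+1}-w^l|_k\ls_{k,l}aN^{-\frac12}(\Gamma^2N^{-\frac12})^l .$$
We take $w=w^{l+1}$ with a large $l$ depending only on $m$. The size and the support of $w$ are as claimed. The remaining error $\mathcal N(w^l)-\mathcal N(w^{l+1})$ is $O(N^{-10K})$ in $H^3$, which gives \eqref{resA} in view of \eqref{resU} and \eqref{v}.

All modes of the iterates with $n\ne0$ are supported in $\{x\le N^{1/2}-3N^2(t-t_*)\}$. Indeed, this is true for $U$, every term in a nonzero mode of a product contains a nonzero mode of one of the factors, and the integral transports to the left with speed $3n^2N^2\ge3N^2$. So $W=(U+w-w_0)(t_+)$ has the stated support and size.

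It remains to compute $w_0(t_+)$. As $U$ has no mode with index $0$,
$$\big|\mathcal N(w^l)_0+3\sigma D(v(U^2)_0)\big|_k\ls\Gamma^3|w_0^l|_{k+3}+\Gamma a^2N^{-\frac12}.$$
By induction $|w_0^l|_k\ls\Gamma^2N^{-5/2}$, and so the right hand side is $O(\Gamma^2N^{-3/2})$. Replacing $v(t)$ by $v(t_+)$ on the left causes a smaller error for $t_-\le t\le t_+$. Integrating in $t$ and taking the size of the support into account we obtain
$$\|w_0(t_+)-D(\Phi v(t_+))\|_{H^3}\ls\Gamma^6N^{-\frac{11}4}\le hN^{-\frac52}.$$
By Lemma \ref{kick} and \eqref{v}, $D(\Phi v(t_+))$ differs from $\alpha'Dv(t_+)+\M_{\beta'}v(t_+)$ by $\la\rho^8hN^{-5/2}$ in $H^3$. Finally $\|\M_{\beta'}(v(t_+)-F)\|_{H^3}\ls\rho^9t_+N^{-5/2}$. Since $h=\rho^{-50}$, \eqref{out} follows.
\end{proof}

\section{Estimates for differences of solutions}

The modulation in $U$ grows like $e^{\Gamma t}$. The energy estimate in $L^2$ would allow errors to grow like $e^{2\Gamma t}$, which is of no use here. The norm $\|\cdot\|_*$ gives the correct rate. We write $\|V\|_\F=\int\lb\xi\rb|\widehat V(\xi)|\,d\xi$. This is an algebra norm up to a constant, and $\|V\|_\F\ls\|V\|_{H^3}$.

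\begin{lemma}\label{sharp}
For real $V$ and $r$ let $J(V,r)=\int D(Vr)\,\Lambda^{-2}r$. Then $|J(V,r)|\ls\|V\|_\F\|r\|_*^2$. If $V=2\operatorname{Re}(Be^{2iNx})$, then
$$|J(V,r)|\le\big(N\|B\|_{L^\infty}+CN^{\frac12}\|B\|_\F\big)\|r\|_*^2 .$$
\end{lemma}

\begin{proof}
Let $g=\Lambda^{-1}r$. Using the unitary Fourier transform and averaging $J$ with its complex conjugate we get
$$J(V,r)=\frac i{4\pi}\iint\mu(\zeta,\zeta')\widehat V(\xi-\xi')\widehat g(\xi')\overline{\widehat g(\xi)}\,d\xi\,d\xi',$$
$$\mu(\zeta,\zeta')=\Big(\frac\zeta{1+|\zeta|}-\frac{\zeta'}{1+|\zeta'|}\Big)(1+|\zeta|)^{\frac12}(1+|\zeta'|)^{\frac12}.$$
If $\zeta\zeta'\ge0$, then $|\mu|\le|\zeta-\zeta'|^{1/2}$. Otherwise $|\zeta|+|\zeta'|=|\zeta-\zeta'|$. With $\zeta_\pm=\max(\pm\zeta,0)$ we have in both cases
\begin{equation}\label{mu}
\mu=2(\zeta_+\zeta'_-)^{\frac12}-2(\zeta_-\zeta'_+)^{\frac12}+O(\lb\zeta-\zeta'\rb^{\frac12}).
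\end{equation}
So $|\mu|\ls\lb\zeta-\zeta'\rb$, which proves the first claim. In the second one the two halves of $V$ give complex conjugate contributions, so that
$$J(V,r)=\operatorname{Re}\frac i{2\pi}\iint\mu(\zeta,\zeta')\widehat B\big(\xi-\xi'-(2N,0)\big)\widehat g(\xi')\overline{\widehat g(\xi)}\,d\xi\,d\xi' .$$
Let $p(\zeta)=\sqrt2\,(\zeta_+(2N-\zeta)_+)^{1/4}$ and $\kappa=\zeta-\zeta'-2N$. We claim that
\begin{equation}\label{factor}
|\mu(\zeta,\zeta')-p(\zeta)p(-\zeta')|\ls N^{\frac12}\lb\kappa\rb .
\end{equation}
For $|\kappa|\ge N$ both terms are $O(|\kappa|)$. For $|\kappa|<N$ the second term in \eqref{mu} vanishes. The first one and
$$p(\zeta)p(-\zeta')=2\big(\zeta_+(\zeta-\kappa)_+\big)^{\frac14}\big(\zeta'_-(-\zeta'-\kappa)_+\big)^{\frac14}$$
vanish unless $\zeta>0>\zeta'$. In that case $|\zeta|,|\zeta'|\le3N$, and the two fourth roots equal $|\zeta|^{1/2}$ and $|\zeta'|^{1/2}$ up to $O(|\kappa|^{1/2})$. This proves \eqref{factor}.

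Replacing $\mu$ by $p(\zeta)p(-\zeta')$ therefore costs $CN^{1/2}\|B\|_\F\|g\|_{L^2}^2$. By Plancherel's theorem the resulting integral is at most
$$\|B\|_{L^\infty}\|p(\zeta)\widehat g\|_{L^2}\|p(-\zeta)\widehat g\|_{L^2}\le N\|B\|_{L^\infty}\|g\|_{L^2}^2 .$$
Here we used that $p^2\le2N$ and that, $g$ being real, each of the half planes $\pm\zeta>0$ carries half of its mass.
\end{proof}

\begin{lemma}\label{stab}
Let $A$ be as in Lemma \ref{cross}, and let $\|r_0\|_*\ls\lambda\Gamma\delta N^{-7/2}$ and $\|r_0\|_{H^3}\ls N^{-10}$. Then the solution $u$ with $u(0)=A(0)+r_0$ exists on $[0,t_+]$, and there
$$\|u-A\|_{L^2}\ls N^{-3},\qquad\|u-A\|_{H^3}\ls N^{-\frac18}.$$
\end{lemma}

\begin{proof}
By approximation we may assume that $r_0\in H^\infty$. The difference $r=u-A$ solves
$$r_t+(\pd_x^3+\pd_y^3)r+\sigma D(Vr)=-P(A),\qquad V=3U^2+3R+3Ar+r^2,$$
where $R=A^2-U^2$. Let $\|r\|_{(k)}=\|\lb\xi/N\rb^k\widehat r\|_{L^2}$. We work on an interval on which $\|r\|_{(3)}\le N^{-3}$ and improve this bound to $\|r\|_{(3)}\ls N^{-25/8}$. That proves the lemma by continuity.

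We first collect bounds for the coefficients. A mode $g$ with $|g|_3\ls a$ and with support of area $\ls N^{1/2}\Gamma^2$ has $\|g\|_\F\ls\Gamma^3\delta\le1$. Now $R=v^2$ for $t\le t_-$, and afterwards $R-v^2$ consists of such modes, with $|R-v^2|_4\ls a$. Hence $\|A\|_\F\ls N$, $\|\pd^\gamma A\|_{L^\infty}\ls N^{|\gamma|}$, and
\begin{equation}\label{R}
\|R\|_\F+\sum_{1\le|\gamma|\le4}N^{1-|\gamma|}\|\pd^\gamma R\|_{L^\infty}\ls c(t):=\rho^5+N\mathbf 1_{[t_-,t_+]}(t).
\end{equation}
Note that $\int_0^{t_+}c\,dt\ls1$. Since $\|r\|_\F\ls N^2\|r\|_{(3)}\le N^{-1}$, we have $\|3Ar+r^2\|_\F\ls1$. Let $B=3(U^2)_2$. As $|\U-\U_{00}|\la h$ and $\chi\le1$,
$$N\|B\|_{L^\infty}\le3Na^2(1+h^{\frac12})=\Gamma+\Gamma^{\frac12},\qquad N^{\frac12}\|B\|_\F\ls N^{\frac12}a\Gamma^3\delta\le1 .$$
The modes of $U^2$ with $|n|\ge4$ contain a factor $h^{6m-1}=\Gamma N^{-3}$, so $\|3U^2-2\operatorname{Re}(Be^{2iNx})\|_\F\ls1$. Now Lemma \ref{sharp} gives
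$$\frac d{dt}\|r\|_*\le\big(\Gamma+\Gamma^{\frac12}+Cc(t)\big)\|r\|_*+CN^{-10K},$$
and by \eqref{regime}
\begin{equation}\label{low}
\|r(t)\|_*\ls e^{\Gamma t_+}\big(\|r_0\|_*+N^{-10K}\big)\ls\delta N^{-\frac72}.
\end{equation}

To control the derivatives without further exponential growth we use local smoothing. Let $\phi=\phi_0(N^{-2}(x+y))$, where $\phi_0\in C_c^\infty(\R)$ equals $1$ on $[-1,1]$. Then $\phi=1$ near the support of $U$. Choose $\psi=\psi(x+y)$ with $\psi'=N^{-2}\phi^2$ and $1\le\psi\ls1$, and put
$$\mathcal E=\sum_{|\gamma|\le3}N^{-2|\gamma|}\int\psi(\pd^\gamma r)^2\sim\|r\|_{(3)}^2 .$$
The contribution of $\pd_x^3+\pd_y^3$ to $\mathcal E'$ is
$$\sum_{|\gamma|\le3}N^{-2|\gamma|}\int\big(-3\psi'|\nabla\pd^\gamma r|^2+2\psi'''(\pd^\gamma r)^2\big)\le-c_0\|\phi r\|_{(4)}^2+C\mathcal E$$
with some $c_0>0$. For $D(3Rr)$ we use Leibniz' rule, integrate by parts in the term with four derivatives on $r$, and get $O(c(t)\mathcal E)$ from \eqref{R}. The same standard $H^3$-estimate, carried out in the variables $(Nx,Ny)$, bounds the contribution of $D(3Ar^2+r^3)$ by $CN^2\|r\|_{(3)}\mathcal E\ls\mathcal E$. Since $|\pd^\gamma(U^2)|\ls a^2N^{|\gamma|}$, the contribution of $D(3U^2r)$ is at most
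$$C\Gamma\|\phi r\|_{(4)}\|\phi r\|_{(3)}\le C\Gamma\|\phi r\|_{(4)}^{\frac95}\|\phi r\|_{(-1)}^{\frac15}\le c_0\|\phi r\|_{(4)}^2+C\Gamma^{10}\|\phi r\|_{(-1)}^2 .$$
Finally $\|\phi r\|_{(-1)}\ls\|r\|_{(-1)}\ls N^{1/2}\|r\|_*$. With \eqref{low} and \eqref{resA} we arrive at
$$\mathcal E'\ls c(t)\mathcal E+\Gamma^{10}\delta^2N^{-6}.$$
Therefore $\|r\|_{(3)}\ls N^{-10}+\Gamma^5\delta N^{-3}\ls N^{-25/8}$.
\end{proof}

After the time $t_+$ we do not follow the packet any more. We only need to know that it does not influence what lies to its right. Let $u,\tilde u$ be $H^3$-solutions and $r=u-\tilde u$. If $\psi=\psi(x+y)$ is bounded together with its derivatives, integration by parts gives
\begin{equation}\label{kato}
\begin{split}
\frac d{dt}\int\psi r^2&+3\int\psi'|\nabla r|^2=2\int\psi'''r^2+3\sigma\int\psi'r^4\\
&+6\sigma\int(\psi'\tilde u^2-\psi\tilde uD\tilde u)r^2+\sigma\int(8\psi'\tilde u-2\psi D\tilde u)r^3 .
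\end{split}
\end{equation}
We combine this with the Gagliardo-Nirenberg inequalities on unit squares $q$,
\begin{equation}\label{GN}
\|r\|_{L^4(q)}^4\ls\|r\|_{L^2(q)}^2\|r\|_{H^1(q)}^2,\qquad\|r\|_{L^6(q)}^3\ls\|r\|_{L^2(q)}\|r\|_{H^1(q)}^2 .
\end{equation}

\begin{lemma}\label{left}
Let $0\le t_0<T$ and $L=N^{1/2}$, and let $\rho$ be large depending on $T$. Let $\tilde u\in C([t_0,T];H^3)$ be a solution with
$$\sup_t\|\tilde u(t)\|_{H^1}\le\rho,\qquad\|\tilde u(t_0)\|_{L^2(x+y\le-L/4)}\ls\delta .$$
Let $W\in C_c^\infty$ be supported in $\{x+y\le-L\}$, with $\|W\|_{L^2}\ls\delta$. Then the solution with $u(t_0)=\tilde u(t_0)+W$ exists on $[t_0,T]$, and there
$$\|u-\tilde u\|_{L^2}\ls_T\delta,\qquad\|u\|_{H^1}^2\ls|E(u)|+\rho^4 .$$
\end{lemma}

\begin{proof}
Consider an interval $[t_0,t_1]$ on which $u$ exists and $r=u-\tilde u$ satisfies $\|r\|_{L^2}\le\rho^{-2}$. Put $\psi=e^{x+y}$ and use \eqref{kato} first for the weights $\psi_n=\psi/(1+\psi/n)$. As $u$ and $\tilde u$ are bounded in $W^{1,\infty}$, the right hand side is at most a constant, independent of $n$, times $\int\psi_nr^2$. So $I=\int\psi r^2$ is bounded, $I_1=I+\int\psi|\nabla r|^2$ is integrable in time, and \eqref{kato} holds for $\psi$ itself. By H\"older's inequality, $\|\tilde u\|_{L^6}\ls\rho$ and \eqref{GN}, summed over the squares,
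$$I'+3I_1\ls I+\rho^2I^{\frac13}I_1^{\frac23}+\big(\rho\|r\|_{L^2}+\|r\|_{L^2}^2\big)I_1 .$$
Hence $I'\ls\rho^6I$. Since $I(t_0)\ls e^{-L}\delta^2$ and $\rho^6T\ll L$, we get
$$\|r(t)\|_{L^2(x+y\ge-L/2)}\ls e^{-L/8}\delta .$$
Next apply \eqref{kato} to the pair of solutions $\tilde u$, $0$, with a cutoff at scale $L$ which is $1$ for $x+y\le-L/2$ and $0$ for $x+y\ge-L/4$. This gives
$$\|\tilde u(t)\|_{L^2(x+y\le-L/2)}^2\ls\delta^2+T\rho^4L^{-1}\ls_T\delta^2 .$$
By conservation of mass $\|r\|_{L^2}^2+2\int r\tilde u$ is constant, and at $t_0$ it is $O(\delta^2)$. Thus
$$\|r\|_{L^2}^2\ls_T\delta^2+\rho e^{-L/8}\delta+\delta\|r\|_{L^2},$$
so $\|r\|_{L^2}\ls_T\delta\ll\rho^{-2}$. Furthermore
$$\|\nabla u\|_{L^2}^2\ls|E(u)|+\|u\|_{L^4}^4\ls|E(u)|+\rho^4+\|r\|_{L^2}^2\big(\|\nabla u\|_{L^2}^2+\rho^2\big),$$
which is the claimed bound in $H^1$. By continuity and the local theory we can take $t_1=T$.
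\end{proof}

\section{Proof of the non-uniqueness result for modified ZK}

For $F$ as in \eqref{F} and $b=\rho^{-5K/2}e^{i\vartheta}$ let $\K(F,\rho,\vartheta)$ be the set of all functions
$$\Tr_\alpha(F+\M_bF+r_0)\quad\text{with}\quad|\alpha|\le\rho^{-2K},\quad\|r_0\|_{L^2}\le|b|\rho^{-10},\quad\|r_0\|_{H^3}\le\rho^{-10}.$$
In the weak topology of $H^3$ this is a nonempty compact metrizable set. Observe that $b=\beta$ for $\K(F+f,N,\vartheta)$ and $b=\beta'$ for $\K(F,\rho,\vartheta')$. The preceding estimates combine to the following Proposition, whose iteration gives Theorem \ref{main}.

\begin{prop}\label{step}
Let $F$ satisfy \eqref{F}, let $\rho$ be large, and let $W$ be as in Lemma \ref{cross}. For $g\in\K(F+f,N,\vartheta)$ let $u$ and $\tilde u$ be the solutions with $u(0)=g$ and $\tilde u(t_+)=u(t_+)-W$. Both exist on $[0,t_+]$, and there
\begin{equation}\label{early}
\|u-\tilde u\|_{L^2}\ls\delta,\qquad\|u\|_{H^1}\ls\delta N .
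\end{equation}
The map $g\mapsto\tilde u(0)$ is weakly continuous from $\K(F+f,N,\vartheta)$ to $\K(F,\rho,\vartheta')$. Moreover there is a function $v_*$, supported in $\Omega$ and independent of $\vartheta$ and $g$, with
\begin{equation}\label{signal}
\|\tilde u(t_+)-v_*-\M_{\beta'}F\|_{L^2}\ls\rho^{-40}N^{-\frac52}.
\end{equation}
\end{prop}

\begin{proof}
We have $g=\Tr_\alpha(A(0)+r_0-e_0)$ with $|\alpha|\le N^{-2K}$, $\|r_0\|_*\le\lambda N^{-11}$ and $\|r_0\|_{H^3}\le N^{-10}$. By \eqref{e0} and translation invariance Lemma \ref{stab} applies. As $\|\Tr_\alpha A-A\|_{H^3}\ls N^{4-2K}$, we obtain on $[0,t_+]$
\begin{equation}\label{uA}
\|u-A\|_{L^2}\ls N^{-3},\qquad\|u-A\|_{H^3}\ls N^{-\frac18}.
\end{equation}
Together with \eqref{out} this gives \eqref{signal}, where $v_*$ is $(1+\alpha'D)v(t_+)$ with $\beta$ replaced by $0$ in the definition of $v$.

Put $\tilde A=v+\M_{\beta'}F$ and write $\tilde u=\Tr_{\alpha'}(\tilde A+\tilde r)$. By Taylor's formula $\Tr_{\alpha'}\tilde A$ differs from $(1+\alpha'D)v+\M_{\beta'}F$ by $O(N^{-4})$ in $H^3$. So \eqref{out} and \eqref{uA} show that at $t=t_+$
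\begin{equation}\label{back}
\|\tilde r\|_{L^2}\ls\rho^{-40}N^{-\frac52},\qquad\|\tilde r\|_{H^3}\ls N^{-\frac18}.
\end{equation}
From \eqref{v} we get $\|\tilde A\|_{W^{4,\infty}}\ls\rho^4$ and $\|P(\tilde A)\|_{H^3}\ls\rho^9N^{-5/2}$. As long as $\|\tilde r\|_{H^3}\le1$, the usual energy estimates read
$$\Big|\frac d{dt}\|\tilde r\|_{H^k}\Big|\ls\rho^8\|\tilde r\|_{H^k}+\rho^9N^{-\frac52},\qquad k=0,3 .$$
Since $t_+\le\rho^{-49}$, the solution $\tilde u$ exists on $[0,t_+]$ and \eqref{back} holds on the whole interval. Now $\tilde A(0)=F+\M_{\beta'}F+\M_\beta F$, the last term is $O(\rho^6N^{-5K/2})$ in $H^3$, and $|\alpha'|\le N^{-2}=\rho^{-2K}$. Hence $\tilde u(0)\in\K(F,\rho,\vartheta')$ for large $\rho$. The bounds \eqref{early} follow from \eqref{uA}, \eqref{back} and the size of $U+w$.

Finally, for fixed $\rho$ the solutions $u$ and $\tilde u$ are bounded in $L^\infty([0,t_+];H^3)$, and their time derivatives in $L^\infty([0,t_+];L^2)$, uniformly in $g$. If $g_n\rightharpoonup g$, then along subsequences they converge weakly in $H^3$ for each $t$ and locally uniformly. The limits are solutions, with the values $g$ at $t=0$ and $u(t_+)-W$ at $t=t_+$, respectively. Solutions in $L^\infty_tH^3$ are unique by the energy estimate in $L^2$. This proves the weak continuity.
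\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $N_0$ be large and $N_j=N_{j-1}^K$. For $j\ge1$ we use the construction with $\rho=N_{j-1}$, $N=N_j$, and denote the corresponding $f,\delta,\eta,t_*,t_+$ by $f_j,\delta_j,\eta_j,t_{*,j},t_j$. Then $t_j\downarrow0$, and we may assume $t_1<T$. Put
$$F_j=\varphi+f_1+\dots+f_j,\qquad u_0=\varphi+\sum_{j\ge1}f_j .$$
By \eqref{suppU}, $f_j$ is supported in $\{N_{j-1}^2<x\le N_j^2,\ |y|\le N_j^2\}$. So the terms have disjoint supports and $u_0\in C^\infty$. The constants in \eqref{f} do not depend on the background. Hence $F_j$ satisfies \eqref{F} for $\rho=N_j$, with constants independent of $j$ and $N_0$. By the choice of $m$,
\begin{equation}\label{sum}
\delta_jN_j^s\le N_j^{-\frac1{4m}} .
\end{equation}
Thus \eqref{f} gives $\|u_0-\varphi\|_{H^s}+\|u_0-\varphi\|_{L^\infty}<\e$ for large $N_0$.

Given $\om$, let $\vartheta_0=\om$, $\vartheta_j=\vartheta_{j-1}-3\eta_j^2t_{*,j}$ and $\K_j=\K(F_j,N_j,\vartheta_j)$. Proposition \ref{step} provides continuous maps $\K_j\to\K_{j-1}$ between nonempty compact spaces. Their inverse limit is not empty. So there are $H^3$-solutions $u^{\om,j}$, $j\ge0$, such that $u^{\om,j}(0)\in\K_j$ and $(u^{\om,j},u^{\om,j-1})$ is a pair $(u,\tilde u)$ as in the Proposition for every $j\ge1$.

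As $N_0\to\infty$, the set $\K_0$ shrinks to $\varphi$ in $H^3$, uniformly in $\om$. Hence $u^{\om,0}$ exists on $[0,T]$ and its $H^1$-norm stays below $N_0$. Suppose that $u^{\om,j-1}$ exists on $[0,T]$ with $H^1$-norm at most $N_{j-1}$. By \eqref{signal} we can apply Lemma \ref{left} with $t_0=t_j$. The masses are bounded uniformly in $j$, so \eqref{early} gives $|E(u^{\om,j})|\ls\delta_j^2N_j^2$. Thus $u^{\om,j}$ exists on $[0,T]$, and on this whole interval
\begin{equation}\label{tele}
\|u^{\om,j}-u^{\om,j-1}\|_{L^2}\ls\delta_j,\qquad\|u^{\om,j}\|_{H^1}\ls\delta_jN_j\ll N_j .
\end{equation}
This closes the induction. By interpolation and \eqref{sum} the $u^{\om,j}$ converge in $C([0,T];H^s)$ to some $u^\om$, and
\begin{equation}\label{tail}
\sup_{0\le t\le T}\|u^\om-u^{\om,j}\|_{L^2}\ls\delta_{j+1}\le N_j^{-K/5}.
\end{equation}
Since $\|u^{\om,j}(0)-F_j\|_{H^3}\to0$, we have $u^\om(0)=u_0$. Approximating $u^{\om,j}(0)$ in $H^1$ by test functions we obtain (i).

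To see that $u^\om$ is a solution, apply \eqref{kato} to the pair $u^{\om,j}$, $0$ with $\psi=\tanh(x+y)$. In the quartic term we split $u^{\om,j}$ into $u^{\om,0}$ and a remainder. The remainder is small in $L^2$ by \eqref{tele}, so by \eqref{GN} its contribution can be absorbed. It follows that the $u^{\om,j}$ are bounded in $L^2([0,T];H^1_{loc})$ and in $L^4([0,T];L^4_{loc})$. Hence $u^\om\in L^2([0,T];H^1_{loc})$, the cubes converge locally in $L^1$, and $u^\om$ solves the equation in the sense of distributions.

Now let $\om\ne\om'$ and $j\ge2$, and use the notation of the $j$-th step. The two values of $\beta'$ differ by a number $b$ with $|b|=|e^{i\om}-e^{i\om'}|N^{-5/2}$. By Poincar\'e's inequality in the direction $(1,1)$ and the disjointness of the supports,
$$\|\M_bF_{j-1}\|_{L^2}\gs\rho^{-2}\|\operatorname{Re}(be^{iy})f_1\|_{L^2}\ge c_1\rho^{-2}|b|,$$
where $c_1=\min_\vartheta\|\cos(y+\vartheta)f_1\|_{L^2}>0$ does not depend on $j$. On $\Omega$ we have $W=0$. So \eqref{signal} and \eqref{tail} give, with some $c>0$ independent of $j$,
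$$\|u^\om(t_j)-u^{\om'}(t_j)\|_{L^2(\Omega)}\ge\big(c|e^{i\om}-e^{i\om'}|\rho^{-2}-C\rho^{-40}\big)N^{-\frac52}-CN^{-K/5}.$$
This is positive for all large $j$, which proves (ii).

If $\varphi\in\mathcal O$ and $N_0$ is large, the data $u^{\om,j}(0)$ lie in a fixed closed ball inside $\mathcal O$. By the conservation laws the $u^{\om,j}$ are global, and the second bound in \eqref{tele} holds for all $t$. For any given $T$, Lemma \ref{left} applies to all $j$ beyond some $j_0(T)$. The argument above, with $u^{\om,j_0}$ in place of $u^{\om,0}$, then proves the last assertion.
\end{proof}

\section{Proof of the result for generic data}

\begin{proof}[Proof of Theorem \ref{generic}]
Fix $T$ and a smooth solution $\tilde u$ with datum $\varphi\in\mathcal O\cap C_c^\infty$. In the variables of \eqref{mZK}, Faminskii's maximal function estimate \cite{Fa} states that
$$\|e^{-t\pd_x\Delta}g\|_{L^2_xL^\infty_{y,\,t\in[0,T]}}\ls_T\|g\|_{H^1}.$$
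By Duhamel's formula the first and second derivatives of $\tilde u$ lie in this mixed space. Going back to the variables of \eqref{sym} and using the Sobolev inequality on unit intervals, we see that the numbers
$$c_n=\sup\{|D\tilde u(t,x,y)|^2:\ 0\le t\le T,\ |x+y-n|\le1\},\qquad n\in\Z,$$
are summable. Choose $\psi$ with $1\le\psi\ls1$ and $\psi'=\sum_nc_n\operatorname{sech}(\cdot-n)$, where constants now depend on $\varphi$ and $T$. Then $|D\tilde u|^2\ls\psi'\ls1$ and $|\psi''|+|\psi'''|\ls\psi'$. If $u$ is another smooth solution with datum in $\mathcal O$ and $r=u-\tilde u$, the right hand side of \eqref{kato} is bounded by a multiple of
$$\int\big(r^2+\sqrt{\psi'}\,|r|^3+\psi'r^4\big)\ls\|r\|_{L^2}^2+\|r\|_{L^2}^2\int\psi'\big(r^2+|\nabla r|^2\big),$$
see \eqref{GN}. As long as $\|r\|_{L^2}$ is small, the gradient term is absorbed on the left. Gronwall's lemma and continuity give $\sup_{[0,T]}\|r\|_{L^2}\ls\|r(0)\|_{L^2}$, provided that $\|r(0)\|_{L^2}$ is small enough.

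Consequently, for $n\ge1$ there is an open $L^2$-ball $B(\varphi,n)\subset\mathcal O$ about $\varphi$, such that any two smooth solutions with data in it differ by at most $\frac1n$ in $C([0,n];L^2)$. Let $\mathcal G=\bigcap_n\bigcup_\varphi B(\varphi,n)$. If test functions converge to $u_0\in\mathcal G$, then for each $n$ they eventually lie in a single ball $B(\varphi,n)$. So the solutions form a Cauchy sequence in $C([0,T];L^2)$ for every $T$. Interlacing two such sequences shows that the limit depends only on $u_0$.
\end{proof}

\end{document}
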